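# The classification of all finite-energy instantons on the Euclidean Schwarzschild manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nagy and Oliveira classified the spherically symmetric SU(2) instantons on the Euclidean Schwarzschild manifold. We classify all finite-energy U(n) and SU(n) instantons, with no assumption on symmetry, decay or holonomy at infinity. They correspond bijectively to polystable parabolic bundles of degree zero on $\mathbb P^1\times\mathbb P^1$. We compute their energy and asymptotics, and identify the moduli spaces of irreducible instantons with smooth quasi-projective varieties. For SU(2) we determine which moduli spaces are non-empty, prove that they are connected, and list all instantons of energy at most one. This answers the question of Nagy and Oliveira on the components of the unit-energy moduli space.

## 1. Introduction

The Euclidean Schwarzschild manifold, scaled so that $2m=1$, is $X=\mathbb R^2\times S^2$ with the metric
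$$g=4\Big(1-\frac1r\Big)dt^2+\frac{dr^2}{1-1/r}+r^2g_{S^2},\qquad r\ge1,\quad t\in\mathbb R/2\pi\mathbb Z .$$
Here $S^2$ is the unit sphere. An *instanton* is a smooth anti-self-dual (ASD) unitary connection $A$ on a Hermitian bundle over $X$ with finite energy
$$\mathcal E(A)=\frac1{8\pi^2}\int_X|F_A|^2=\frac1{8\pi^2}\int_X\operatorname{tr}(F_A\wedge F_A).$$
The orientation is immaterial, since $t\mapsto-t$ is an isometry. Spaces of instantons modulo gauge carry the quotient $C^\infty_{\rm loc}$ topology.

### 1.1. Previous results

Charap and Duff [CD] found an irreducible SU(2) instanton of energy 1 and a series of energy $2k^2$. Etesi and Hausel [EH] showed that the latter are exactly the reducible SU(2) instantons. Further symmetric solutions were found numerically [BR, MT]. Etesi and Jardim [EJ] computed dimensions of moduli spaces of rapidly decaying instantons.

The strongest classification known to us is that of Nagy and Oliveira [NO]. Irreducible **spherically symmetric SU(2)** instantons have energy $\mathcal E\in(0,2)$. They form a point if $\mathcal E<1$ and a 2-sphere if $1\le\mathcal E<2$. Nagy and Oliveira ask whether the unit-energy moduli space has other components.

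Two other lines of work are relevant.

* Cherkis, Larraín-Hubach and Stern [CLS] proved quadratic curvature decay on multi-Taub–NUT and related ALF spaces. They assume that the asymptotic holonomy has distinct eigenvalues.
* Correspondences between Hermitian–Einstein metrics and parabolic bundles go back to [MS, S]; see [LN, LT] for surfaces. Biquard [B] treats Poincaré-type metrics, under polystability and slope conditions on the graded bundles along the divisor. These results concern metrics with prescribed behaviour at the divisor.

Here the behaviour at infinity is derived from finite energy alone.

### 1.2. Parabolic bundles

The coordinate $z=\sqrt{r-1}\,e^{r/2+it}$ identifies $X$ with $\mathbb C\times\mathbb P^1=Z\setminus D$, where $Z=\mathbb P^1\times\mathbb P^1$ and $D=\{z=\infty\}$. Put $\mathcal O(1,0)=\mathcal O(D)$, let $\mathcal O(0,1)$ be the pull-back of $\mathcal O_{S^2}(1)$, and set $\deg\mathcal O(a,b)=a+b$.

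A *parabolic bundle* $V_*$ consists of a vector bundle $V$ on $Z$, subbundles $V|_D=G_1\supsetneq\dots\supsetneq G_{l+1}=0$, and weights $0\le\gamma_1<\dots<\gamma_l<1$.

Each $G_\nu/G_{\nu+1}$ is a sum of line bundles on $D\cong\mathbb P^1$, to which we give the weight $\gamma_\nu$. We list all these summands as $\mathcal O(k_1),\dots,\mathcal O(k_n)$, with weights $\alpha_1,\dots,\alpha_n$.

For a saturated subsheaf $S\subset V$, the *parabolic degree* $\operatorname{pdeg}S$ is $\deg S$ plus the sum of the weights induced on $S$ at the generic point of $D$. A parabolic bundle of parabolic degree zero is *stable* if $\operatorname{pdeg}S<0$ whenever $0<\operatorname{rk}S<n$. It is *polystable* if it is a direct sum of such stable bundles.

### 1.3. New results

**Theorem A.** *For every $n\geq1$, filtering holomorphic sections by their growth gives a bijection*
$$\frac{\{\mathrm U(n)\text{ instantons on }X\}}{\text{gauge}}\ \longleftrightarrow\ \frac{\{\text{polystable }V_*\text{ of rank }n,\ \operatorname{pdeg}V=0\}}{\text{isomorphism}} .$$
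*Irreducible instantons correspond to stable bundles, and $\mathrm{SU}(n)$ instantons to bundles with $\sum k_j=0$. Moreover:*

1. *$\mathcal E(A)=c_2(V)-\tfrac12c_1(V)^2-\sum_j\alpha_jk_j$.*
2. *The holonomy around the $t$-circles has eigenvalues $\exp2\pi i\big(\alpha_j+k_j/r+o(1/r)\big)$.*
3. *$r^4|F_A|_g^2\to\frac12\sum_jk_j^2$ uniformly as $r\to\infty$. If all $k_j$ vanish, then $|F_A|_g=O(r^{-3})$.*

The *type* of an instanton consists of its energy, its weights with multiplicities, and the sums $\sum_{\alpha_j=\gamma_\nu}k_j$. By Theorem A, the type determines the Chern classes of $V$.

**Theorem B.** *The bijection is a homeomorphism from the space of irreducible instantons of a given type onto the moduli space of stable parabolic bundles of that type. If non-empty, this is a smooth quasi-projective variety of complex dimension*
$$2nc_2(V)-(n-1)c_1(V)^2-n^2+1+\sum_{\alpha_i>\alpha_j}(k_j-k_i+1).$$

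For SU(2), write the limiting holonomy eigenvalues as $e^{\pm2\pi i\alpha}$ with $0\le\alpha\le\frac12$. If $0<\alpha<\frac12$, define the *magnetic charge* $k\in\mathbb Z$ by the expansion $\exp\big(\pm2\pi i(\alpha-k/r+o(1/r))\big)$.

**Theorem C.** *The non-empty moduli spaces of irreducible $\mathrm{SU}(2)$ instantons of fixed type are exactly the following, where $c=c_2(V)\in\mathbb Z$. Each is connected.*

| Holonomy | Space | Range | Energy | Real dimension |
|---|---|---|---|---|
| $\alpha=0$ | $\mathcal M_0(c)$ | $c\ge2$ | $c$ | $8c-6$ |
| $0<\alpha<\frac12$ | $\mathcal M_\alpha(c,k)$ | $c\ge1,\ k\le c$ | $c-(1-2\alpha)k$ | $8c-4k-4$ |
| $\alpha=\frac12$ | $\mathcal M_{1/2}(c)$ | $c\ge1$ | $c$ | $8c-6$ |

Let $\mathcal R_k$ be the space of rational maps $\mathbb P^1\to\mathbb P^1$ of degree $k\geq 1$, modulo Möbius transformations of the target. It is connected, of real dimension $4k-4$.

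**Theorem D.** *For the group $\mathrm{SU}(2)$ the following hold.*

1. *$\mathcal M_\alpha(k,k)\cong\mathcal R_k$. Thus for every real $\mathcal E>0$ and every integer $k>\mathcal E$ there is a family $\mathcal R_k$ of irreducible instantons of energy $\mathcal E$.*
2. *For $0<\mathcal E<1$, the connected components of the space of all instantons of energy $\mathcal E$ are $\mathcal R_1,\mathcal R_2,\mathcal R_3,\dots$. The point $\mathcal R_1$ is the instanton of [NO].*
3. *The connected components of the space of all instantons of energy 1 are $\mathcal R_2,\mathcal R_3,\dots$ and*
$$\mathcal M_{1/2}(1)\ \cup\bigcup_{0<\alpha<1/2}\mathcal M_\alpha(1,0).$$
*Here $\mathcal M_{1/2}(1)\cong\mathbb P^1$ is the sphere of [NO], and $\mathcal M_\alpha(1,0)\cong\mathbb C\times\mathbb P^1$.*

So the Nagy–Oliveira sphere is the whole unit-energy moduli space if the holonomy at infinity is required to be central. Without that requirement it is a proper subset of one of infinitely many components. Part 1 is an analogue of Jarvis's description of Euclidean monopoles by rational maps [J].

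The main new analytic step is Theorem 3.1, which proves quadratic curvature decay without any assumption on the holonomy. We combine it with two theorems of Mochizuki, stated in §4. We use Uhlenbeck's $\varepsilon$-regularity, compactness and removable singularity theorems freely [DK].

## 2. The Kähler model

As in [NO], we use conformal invariance. Put $w=1/z$,
$$s=\log|z|=\tfrac12\big(r+\log(r-1)\big),\qquad R^2=\frac{r^3}{4(r-1)} .$$
Then
$$g_K:=r^{-2}g=R^{-2}(ds^2+dt^2)+g_{S^2}$$
is a product Kähler metric on $\Sigma\times S^2$, where $\Sigma=\mathbb C$. Both factors have area $4\pi$. A connection is ASD exactly when it is the Chern connection of a Hermitian holomorphic bundle and $\Lambda F=0$.

Since $R\sim s$, the metric $g_K$ is of Poincaré type along $D$. The universal cover of the end has bounded geometry and is asymptotic to $\mathbb H^2\times S^2$. **Outside §3, norms and integrals refer to $g_K$ unless marked otherwise.**

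We write $\Delta=\operatorname{div}\operatorname{grad}$. On functions of $r$ one has $\Delta\phi=r^2\big((1-1/r)\phi'\big)'$. For $r>1$ this gives
$$\Delta r=1,\quad\Delta\log(r-1)=-1,\quad\Delta s=0,\quad \Delta r^{-\gamma}=\gamma(\gamma+1)r^{-\gamma}-\gamma(\gamma+2)r^{-\gamma-1}.\tag{2.1}$$
Let $h_{FS}$ be the Fubini–Study metric on $\mathcal O(0,1)$. The metric $e^{-\phi(z)}h_{FS}^b$ on $\mathcal O(0,b)$ has curvature
$$iF=\tfrac12(\Delta\phi\ \omega_\Sigma+b\,\omega_{S^2}).\tag{2.2}$$

A holomorphic section $\sigma$ of a Hermitian holomorphic bundle satisfies
$$\Delta|\sigma|^2=2|\nabla\sigma|^2-2\langle i\Lambda F\sigma,\sigma\rangle,\qquad 
\Delta\log|\sigma|^2=\frac{2|\nabla^\perp\sigma|^2-2\langle i\Lambda F\sigma,\sigma\rangle}{|\sigma|^2}.\tag{2.3}$$
Here $\nabla^\perp\sigma$ is the part of $\nabla\sigma$ orthogonal to $\sigma$. The second identity holds where $\sigma\ne0$. The lower bounds it gives for $\Delta\log|\sigma|^2$ hold everywhere in the sense of distributions.

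**Lemma 2.1.** *Let $f:X\to[-\infty,\infty)$ be locally the sum of a subharmonic and a smooth function, with $f\le o(r)$ as $r\to\infty$. Let $B\ge0$.*

* *(a) If $\Delta f\ge-B$, then $f\le\max_{r=3}f+B\log r$ for $r\ge3$.*
* *(b) If $\Delta f\ge-B/r$, then $f\le\max_{r=3}f+B$ for $r\ge3$.*
* *(c) If $\Delta f\ge0$, then $f$ is constant.*

*Proof.* By (2.1), the function $f-B\log(r-1)$ in case (a), or $f+B/r$ in case (b), is subharmonic for $r>3$. After subtracting $\varepsilon s$ it tends to $-\infty$. Apply the maximum principle and let $\varepsilon\to0$. In case (c) this shows that $f$ attains its maximum. ∎

**Lemma 2.2.** *A holomorphic homomorphism $\phi$ between two ASD bundles on $X$ with $\log|\phi|\le o(r)$ is parallel.*

*Proof.* By (2.3) and Lemma 2.1(c), $|\phi|$ is constant. Hence $2|\nabla\phi|^2=\Delta|\phi|^2=0$. ∎

If such a $\phi$ is invertible, the unitary factor in its polar decomposition is a gauge equivalence.

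## 3. Finite energy implies quadratic decay

**Theorem 3.1.** *Every instanton on $X$ satisfies $|F_A|_g=O(r^{-2})$. Equivalently, $F_A$ is bounded with respect to $g_K$.*

For a monopole, the norm of the Higgs field is subharmonic [JT]. Our substitute is the distance from the holonomy to its limiting conjugacy class. Splitting the curvature according to the centraliser of the holonomy is an idea also used in [CLS].

*Proof.* On $\{r\ge2\}$ use the conformal metric
$$R^2g_K=dt^2+g_Y,\qquad g_Y=ds^2+R^2g_{S^2}.$$
It is uniformly equivalent to $g$. The end $Y$ is asymptotically Euclidean. Since $R^2\partial_s(1/r)=-\frac12$, we have
$$\Delta_Y(1/r)=0,\qquad \Delta_Y r^{-2}=O(r^{-4}).$$
By $\varepsilon$-regularity, $|F|\to0$ at infinity. Define non-negative functions on $Y$ by
$$u^2=\int_0^{2\pi}|F|^2dt,\qquad v^2=\int_0^{2\pi}|\nabla F|^2dt .$$
Then $u\in L^2(Y)$ and $u\to0$. Integrate the Bochner inequality $\frac12\Delta|F|^2\ge|\nabla F|^2-C(|F|+|\mathrm{Rm}|)|F|^2$ over the circles to get
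$$\Delta_Yu^2\ge2v^2-o(1)\,u^2.\tag{3.1}$$

**Step 1: the holonomy.** Pull back to $\mathbb R\times Y$ and identify the fibres along $\mathbb R$ by parallel transport. Then $A$ becomes a path $\nabla^t$ of connections over $Y$, with $\partial_t\nabla^t=\Theta(t):=F(\partial_t,\cdot)$. Anti-self-duality gives $|F|^2=2|\Theta|^2$, and the Yang–Mills equation gives $\operatorname{div}^t\Theta(t)=0$.

If $\Omega$ is the holonomy based at $t=0$, then
$$\nabla^{2\pi}=\Omega^{-1}\circ\nabla^0\circ\Omega,\qquad\Theta(2\pi)=\Omega^{-1}\Theta(0)\Omega .$$
Therefore
$$\theta:=\Omega^{-1}\nabla^0\Omega=\int_0^{2\pi}\Theta(t)\,dt .$$
For $t\in[0,2\pi]$ we have $|\nabla^t-\nabla^0|\le Cu$. Thus $\operatorname{div}^0\theta=\int(\operatorname{div}^0-\operatorname{div}^t)\Theta\,dt$ is $O(u^2)$. Write $\Delta^0=\operatorname{div}^0\nabla^0$, and let $\theta_i$ be the components of $\theta$ in an orthonormal frame. Then $\Delta^0\Omega=\Omega(\sum\theta_i^2+\operatorname{div}^0\theta)$, so
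$$|\nabla^0\Omega|\le Cu,\qquad|\Delta^0\Omega|\le Cu^2.\tag{3.2}$$
Also $|\Theta(t)-\Theta(t')|\le Cv$ on $[0,2\pi]$. This gives
$$u\le C(|\theta|+v),\qquad|[\Omega,\theta]|\le Cv.\tag{3.3}$$

Each function $\operatorname{tr}\Omega^j$ is Lipschitz and has gradient in $L^2(Y)$. By the Sobolev inequality in dimension three, it differs from a constant by an $L^6$ function. A Lipschitz $L^6$ function tends to zero. Hence the conjugacy class of $\Omega$ converges at infinity to a conjugacy class $\mathcal C\subset\mathrm U(n)$.

**Step 2: two differential inequalities.** Let $\delta$ be the Euclidean distance to the compact submanifold $\mathcal C$ in the space of $n\times n$ matrices. Put $\delta_\varepsilon=(\delta^2+\varepsilon^2)^{1/2}$. In a tubular neighbourhood of $\mathcal C$, the function $\delta^2$ is smooth and
$$\tfrac12\operatorname{Hess}\delta^2=\Pi+O(\delta),\qquad|d\delta_\varepsilon|\le1,\qquad\operatorname{Hess}\delta_\varepsilon\ge-C .$$
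Here $\Pi$ is the orthogonal projection to the normal space at the nearest point of $\mathcal C$, and $C$ is independent of $\varepsilon$.

To see this, recall that off $\mathcal C$ the Hessian of $\delta$ has eigenvalue $0$ in the radial direction, $1/\delta$ in the other normal directions, and bounded eigenvalues in the tangential directions. Also $\operatorname{Hess}\delta_\varepsilon\ge(\delta/\delta_\varepsilon)\operatorname{Hess}\delta$ there. The bounds extend to $\mathcal C$ by continuity.

These functions are invariant under unitary conjugation. So $\psi=\delta(\Omega)$ and $\psi_\varepsilon=\delta_\varepsilon(\Omega)$ are functions on $Y$, and $\psi\to0$. The chain rule and (3.2) give, for large $r$,
$$\Delta_Y\psi_\varepsilon\ge-Cu^2,\qquad\Delta_Y\psi^2\ge2|\Pi(\Omega\theta)|^2-C\psi u^2.\tag{3.4}$$

Let $\Omega_0\in\mathcal C$ be the point nearest to $\Omega$. For $\xi\in\mathfrak u(n)$, the normal component of $\Omega_0\xi$ is $\Omega_0$ times the projection of $\xi$ to the centraliser of $\Omega_0$. Thus
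$$|\xi|\le|\Pi(\Omega_0\xi)|+C|[\Omega_0,\xi]|,$$
with $C$ depending only on $\mathcal C$. Apply this to the $\theta_i$, using (3.3) and $|\Omega-\Omega_0|=\psi$. We obtain
$$u\le C\big(|\Pi(\Omega\theta)|+v+\psi u\big).$$
Since $\psi\to0$, (3.4) now gives $\Delta_Y\psi^2\ge C^{-1}u^2-Cv^2$ for large $r$. Adding a multiple of (3.1), we find constants $C_0,r_0$ such that
$$Q:=\psi^2+C_0u^2\quad\text{satisfies}\quad\Delta_YQ\ge C^{-1}u^2\quad\text{for }r\ge r_0.\tag{3.5}$$

**Step 3: the maximum principle.** By (3.4) and (3.5), the function $\psi_\varepsilon+C_1Q$ is subharmonic on $\{r\ge r_0\}$ for a constant $C_1$ independent of $\varepsilon$. It tends to $\varepsilon$ at infinity. Comparing it with the harmonic function $\varepsilon+C/r$ and letting $\varepsilon\to0$ gives $\psi\le C/r$.

Now (3.5) gives $\Delta_YQ\ge C^{-1}Q-Cr^{-2}$. We have $Q\to0$ and $\Delta_Yr^{-2}=O(r^{-4})$. After enlarging $r_0$, comparison with a large multiple of $r^{-2}$ therefore gives $Q\le Cr^{-2}$.

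**Step 4: unwrapping the circle.** Let $y\in Y$ have large radius $r$, and put $\rho=\kappa r$ for a small fixed $\kappa>0$. Choose a cutoff $\chi\geq0$ equal to 1 on $B_\rho(y)$, supported in $B_{2\rho}(y)$, with $|\Delta_Y\chi|\le C\rho^{-2}$. By (3.5),
$$\int_{B_\rho(y)}u^2\le C\int Q\,|\Delta_Y\chi|\le C\rho r^{-2}.$$
A ball of radius $\rho\ge1$ in $\mathbb R\times Y$ centred over $y$ covers each point of $S^1\times Y$ at most $C\rho$ times. The energy in this ball is therefore at most $C\rho^2r^{-2}=C\kappa^2$, with $C$ independent of $\kappa$.

Rescaled to unit radius, these balls converge smoothly to the Euclidean ball as $r\to\infty$. For small $\kappa$, $\varepsilon$-regularity gives $|F|\le C\rho^{-2}$ at the centre. ∎

## 4. Adapted metrics and two theorems of Mochizuki

### 4.1. Orders of sections

Let $V_*$ be a parabolic bundle. A holomorphic frame $(e_j)$ of $V$ near a point of $D$ is *adapted* if each $G_\nu$ is spanned by the $e_j|_D$ with $\alpha_j\ge\gamma_\nu$.

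For a section $\sigma=\sum f_Ie_I$ of $\Lambda^pV$ that is meromorphic along $D$, put
$$\operatorname{ord}\sigma=\min_I\Big(\operatorname{ord}_Df_I+\sum_{j\in I}\alpha_j\Big).$$
The same definition applies after twisting by $\mathcal O(0,b)$. Morphisms of parabolic bundles are the bundle maps that do not decrease $\operatorname{ord}$.

A metric on $V|_X$ is *adapted* if, for adapted frames, the Gram matrix of $(|w|^{-\alpha_j}e_j)$ and its inverse are bounded by a power of $r$. Recall that $-\log|w|^2=r+O(\log r)$. So for an adapted metric and a holomorphic section $\sigma$ over $X$,
$$\log|\sigma|^2\le-\lambda r+O(\log r)\iff\sigma\text{ is meromorphic along }D\text{ and }\operatorname{ord}\sigma\ge\lambda.\tag{4.1}$$
Likewise, parabolic morphisms are the holomorphic maps over $X$ of polynomial growth in $r$.

Let $S\subset V$ be saturated of rank $p$, with $\det S=\mathcal O(a,b)$. The inclusion $\det S\to\Lambda^pV$ gives a section $\sigma_S$ of $\Lambda^pV(0,-b)$ over $X$ with isolated zeros. The section $z^a\sigma_S$ generates $\det S(0,-b)$ along $D$. At a generic point of $D$, the sheaf $S$ is spanned by part of an adapted frame. The induced weights therefore sum to $\operatorname{ord}\sigma_S-a$, and
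$$\operatorname{pdeg}S=b+\operatorname{ord}\sigma_S.\tag{4.2}$$

### 4.2. The model metric

Put $\phi_j=2\alpha_js+k_j\log(r-1)$. On the end of $X$, let $A_{\rm sp}$ be the Chern connection of
$$\bigoplus_j\big(\mathcal O(0,k_j),\ e^{-\phi_j}h_{FS}^{k_j}\big).\tag{4.3}$$
By (2.1) and (2.2),
$$iF_{A_{\rm sp}}=\tfrac12\operatorname{diag}(k_j)(\omega_{S^2}-\omega_\Sigma),\tag{4.4}$$
so $A_{\rm sp}$ is ASD. Its holonomy around the $t$-circles is
$$\operatorname{diag}(e^{\pi i\partial_s\phi_j})=\operatorname{diag}(e^{2\pi i(\alpha_j+k_j/r)}).\tag{4.5}$$

**Lemma 4.1.** *Suppose $\operatorname{pdeg}V=0$. There is an adapted metric $h_0$ whose Chern connection $A_0$ satisfies $\operatorname{tr}\Lambda F_{A_0}=0$ on $X$. On the end, $(V,h_0)$ is smoothly isometric to (4.3), and $A_0-A_{\rm sp}$ and all its covariant derivatives are $O(e^{-\varepsilon r})$ for some $\varepsilon>0$.*

In particular, $F_{A_0}$ is bounded with all derivatives, and $|\Lambda F_{A_0}|\le B/r$.

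*Proof.* On a neighbourhood of $D$ in $Z$, choose a smooth isomorphism $V\cong\bigoplus\mathcal O(0,k_j)$ that splits the flag on $D$ and induces the given holomorphic decomposition of the graded bundle. Use it to transport the metric (4.3) to $V$. Differences of weights are less than 1, so this metric is adapted.

Let $\det V=\mathcal O(a,b)$. Then $b=\sum k_j$ and $a+b=-\sum\alpha_j$. The metric $e^{br}h_{FS}^b$ on $\det V|_X$ is ASD. In the trivialisation given by $z^a$ near $D$, it equals $e^{-\sum\phi_j}h_{FS}^b$.

On $D$, our splitting induces a constant multiple of that trivialisation. Rescaling one summand by a smooth function that is constant on $D$, we arrange that it induces exactly that trivialisation near $D$. We can then extend $h_0$ over $X$ with $\det h_0=e^{br}h_{FS}^b$.

In the splitting, write $\bar\partial_V=\bar\partial+\beta$, so that $A_0-A_{\rm sp}=\beta-\beta^*$. Write $\beta=\beta'd\bar w+\beta''d\bar\zeta$, where $\zeta$ is a coordinate on $S^2$. The entry $\beta''_{ij}$, from the $j$-th to the $i$-th summand, vanishes on $D$ unless $\alpha_i>\alpha_j$. Also $|d\bar w|=O(r|w|)$.

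Up to powers of $r$, the norm of $\beta_{ij}$ is therefore $O(|w|^{\alpha_i-\alpha_j})$ if $\alpha_i>\alpha_j$, and $O(|w|^{1+\alpha_i-\alpha_j})$ otherwise. Both exponents are positive. These bounds persist under $\partial_s$, $\partial_t$ and derivatives along $S^2$. ∎

### 4.3. The quoted theorems

**Theorem M1** ([M1, Theorems 21.3.1 and 21.3.2]; see [FFO] for a detailed exposition). *Let $(E,h)$ be a Hermitian holomorphic bundle on $Z\setminus D$ whose curvature is bounded with respect to $h$ and a Poincaré-type metric. Then there is a parabolic bundle $V_*$ with $V|_X=E$ for which $h$ is adapted. Its local sections of order at least $\lambda$ are those with $|\sigma|_h=O(|w|^{\lambda-\varepsilon})$ for all $\varepsilon>0$.*

Adaptedness is Mochizuki's "weak norm estimate". The bundle $V_*$ is algebraic by GAGA.

**Theorem M2** ([M2, Assumption 2.1 and Theorem 2.5], extending [S]). *Let $M$ be a connected Kähler manifold with an integrable function $\varphi>0$. Assume that bounded subharmonic functions are harmonic, and that every bounded $f\ge0$ with $\Delta f\ge-B\varphi$ satisfies $\sup f\le C(B)(1+\int f\varphi)$.*

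*Let $(E,h_0)$ be a Hermitian holomorphic bundle with $|\Lambda F_{h_0}|\le B\varphi$. For a saturated analytic subsheaf $S$ put*
$$\deg(S,h_0)=\int i\Lambda\operatorname{tr}F_{h_0|S}\in[-\infty,\infty),$$
*integrating over the set where $S$ is a subbundle. Suppose that $\deg(S,h_0)/\operatorname{rk}S<\deg(E,h_0)/\operatorname{rk}E$ whenever $0<\operatorname{rk}S<\operatorname{rk}E$.*

*Then there is a metric $h$, uniformly equivalent to $h_0$, such that $\det h=\det h_0$, the trace-free part of $\Lambda F_h$ vanishes, and $\bar\partial(h_0^{-1}h)\in L^2$.*

The manifold $(X,g_K)$ satisfies the hypotheses with $\varphi=1/r$. This follows from Lemma 2.1(b), (c) and the local mean value inequality $\sup_{r\le3}f\le C(B+\int_{r\le4}f)$.

## 5. The correspondence

### 5.1. From instantons to parabolic bundles

Let $A$ be an instanton on $(E,h)$. Theorems 3.1 and M1 give a parabolic bundle $V_*$ for which $h$ is adapted. The construction commutes with orthogonal direct sums and with rotations of $S^2$.

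For a non-zero saturated $S\subset V$, put $f=\log|\sigma_S|^2+r\operatorname{ord}\sigma_S$. By (4.1), $f\le O(\log r)$. By (2.1)–(2.3) and (4.2),
$$\Delta f=\operatorname{pdeg}S+2|\nabla^\perp\sigma_S|^2/|\sigma_S|^2\tag{5.1}$$
away from the zeros of $\sigma_S$.

For $S=V$, the last term vanishes and $|f|=O(\log r)$. One of $\pm f$ is subharmonic, hence constant. So $\operatorname{pdeg}V=0$.

If $\operatorname{pdeg}S\ge0$, then $f$ is constant by Lemma 2.1(c). Then $\sigma_S$ has no zeros, and (5.1) gives $\nabla^\perp\sigma_S=0$. Thus $S|_X$ is a parallel subbundle. Irreducible instantons therefore give stable bundles. Every instanton is an orthogonal sum of irreducible ones, so $V_*$ is polystable, and it is stable exactly when $A$ is irreducible.

An isomorphism of parabolic bundles has polynomial growth. By Lemma 2.2, the map $[A]\mapsto[V_*]$ is injective.

By (5.1) with $S=V$, the metric $\det h$ is a constant multiple of $e^{br}h_{FS}^b$, where $b=\sum k_j$. Since $X$ is simply connected, $A$ is an $\mathrm{SU}(n)$ connection exactly when $b=0$. A unitary equivalence between $\mathrm{SU}(n)$ connections has constant determinant, so it can be rescaled to lie in $\mathrm{SU}(n)$.

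### 5.2. From parabolic bundles to instantons

It suffices to treat a stable $V_*$. Take $h_0$ from Lemma 4.1, so that $\deg(V|_X,h_0)=0$.

**Lemma 5.1.** *If $S\subset V|_X$ is a saturated analytic subsheaf of rank $0<p<n$, then $\deg(S,h_0)<0$.*

*Proof.* We may assume that $d=\deg(S,h_0)/8\pi^2$ is finite. Since $H^1(X,\mathcal O)=H^2(X,\mathcal O)=0$, we have $\det S\cong\mathcal O(0,b)|_X$ for some $b$. This gives a holomorphic section $\sigma$ of $\Lambda^pV(0,-b)|_X$ with isolated zeros. Put $f=\log|\sigma|^2$.

The curvature of $h_0$ is bounded, so $2i\partial\bar\partial f\ge-C_2(\omega_\Sigma+\omega_{S^2})$ for some $C_2$. The singularities of $f$ are logarithmic and of real codimension four, so the measure $\Delta f$ has no mass there. Elsewhere $i\Lambda\operatorname{tr}F_{h_0|S}=\frac12(b-\Delta f)$. As $X$ has volume $16\pi^2$,
$$\int_X\Delta f=16\pi^2(b-d).$$

Let $\bar f(z)$ be the mean of $f$ over $\{z\}\times S^2$. Then $\bar f+C_2r$ is subharmonic on $\mathbb C$, and its Laplacian is a measure $\mu$ of finite mass $4\pi(b-d+C_2)$. Hence
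$$\bar f(z)+C_2r=\operatorname{Re}\Phi(z)+\frac1{2\pi}\int\log\frac{|z-\xi|}{1+|\xi|}\,d\mu(\xi)$$
for an entire function $\Phi$. Replace $\sigma$ by $e^{-\Phi/2}\sigma$. Since $|z-\xi|\le(1+|z|)(1+|\xi|)$, we now have
$$\bar f\le(b-d)r+O(\log r).$$

On each sphere $\Delta_{S^2}f\ge-C_2$, so Green's formula on $S^2$ gives $f\le\bar f+C$. By (4.1), $\sigma$ is meromorphic along $D$ and $\operatorname{ord}\sigma\ge d-b$.

The kernel $\bar S\subset V$ of exterior multiplication by $\sigma$ is thus a saturated algebraic subsheaf extending $S$. The ratio $\sigma/\sigma_{\bar S}$ is a nowhere vanishing regular function on $X$, hence constant. By (4.2) and stability,
$$d\le b+\operatorname{ord}\sigma=\operatorname{pdeg}\bar S<0.\qquad∎$$

Theorem M2 now gives a metric $h$, uniformly equivalent to $h_0$, whose Chern connection $A$ is ASD. It also gives $\eta=A-A_0\in L^2$. We check that the energy is finite.

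Any two connections $A$ and $A'=A-\eta$ satisfy
$$\operatorname{tr}F_A^2-\operatorname{tr}F_{A'}^2=d\operatorname{tr}\big(\eta\wedge(F_A+F_{A'})-\tfrac13\eta^3\big).\tag{5.2}$$
For $A'=A_0$, the form $\eta$ has type $(1,0)$, so $\eta^3=0$. Let $\chi=\chi_0(r/T)$, where $\chi_0$ is a fixed cutoff equal to 1 on $[0,1]$. Then $|d\chi|\le C$ independently of $T$. Multiplying (5.2) by $\chi^2$ and integrating gives
$$\|\chi F_A\|_{L^2}^2\le C+C\|\eta\|_{L^2}\big(\|\chi F_A\|_{L^2}+\|F_{A_0}\|_{L^2}\big).$$
Letting $T\to\infty$ shows that $F_A\in L^2$.

Since $h$ is adapted to $V_*$, the parabolic bundle of $A$ is $V_*$. This proves the bijection in Theorem A.

## 6. Energy and asymptotics

Let $A$ be any instanton, with metric $h$ and parabolic bundle $V_*$. Let $h_0$ be as in Lemma 4.1.

**Proposition 6.1.** *The metrics $h$ and $h_0$ are uniformly equivalent. Both $\eta=A-A_0$ and $F_A-F_{A_0}$ tend to zero uniformly as $r\to\infty$.*

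*Proof.* Regard the identity as a holomorphic homomorphism $\iota:(V,h_0)\to(V,h)$, so that $\nabla\iota=\eta$. The functions $\log|\iota^{\pm1}|^2$ are $O(\log r)$ and have Laplacian at least $-B/r$. By Lemma 2.1(b) they are bounded above. This proves the equivalence.

By (2.1) and (2.3), for large $C$ the bounded function $f=|\iota|^2+C/r$ satisfies $\Delta f\ge2|\nabla\iota|^2$ on $\{r\ge3\}$. Let $\bar f(s)$ be its mean over $S^1\times S^2$. Then $R^2\bar f''$ is the mean of $\Delta f$. A bounded convex function on a half-line satisfies $\int s\bar f''ds<\infty$. Since $s\sim r/2$, we get
$$\int_Xr\,|\eta|^2<\infty .$$

In the universal cover of the end, a unit ball centred at radius $r$ covers each point at most $Cr$ times, and the radius is comparable to $r$ throughout the ball. So the $L^2$ norm of $\eta$ on such balls tends to zero.

On these balls the curvatures of $A$ and $A_0$ are bounded with all derivatives. For $A$ this follows from Theorem 3.1 and interior estimates for the ASD equation. Interior estimates for $\bar\partial\iota=0$ then bound all derivatives of $\iota$. By interpolation, $\nabla\iota$ and $\nabla^2\iota$ tend to zero uniformly. Finally, $F_A-F_{A_0}$ is the skew-symmetrisation of $\nabla^2\iota$. ∎

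**Proof of Theorem A(1).** Let $A_1$ be a connection on $V|_X$ that equals $A_{\rm sp}$ for $s\ge s_0-1$, with $s_0$ large. The form $A-A_1$ and both curvatures are bounded, and $\{r=T\}$ has volume $O(1/T)$. By (5.2),
$$\mathcal E(A)=-\int_X\operatorname{ch}_2(A_1).$$

Define $A_2$ by modifying the functions $\phi_j(s)$ on $\{s>s_0\}$ so that they vanish for large $s$. Then $A_2$ extends to a smooth connection on $V\to Z$. By (2.2), a metric $e^{-\phi(s)}h_{FS}^k$ satisfies
$$\int_{s\ge s_0}\operatorname{ch}_2=\frac k2\big(\phi'(\infty)-\phi'(s_0)\big).$$
Since $\phi_j'(\infty)=2\alpha_j$, we get $\int_X\operatorname{ch}_2(A_1)=\operatorname{ch}_2(V)+\sum\alpha_jk_j$. ∎

**Proof of Theorem A(2).** The $t$-circles have length $O(1/r)$, and $A-A_{\rm sp}\to0$. So the holonomy of $A$ differs by $o(1/r)$ from the diagonal matrix (4.5). Gershgorin's theorem gives the statement about eigenvalues. ∎

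**Proof of Theorem A(3).** By Proposition 6.1 and (4.4),
$$r^4|F_A|_g^2=*\operatorname{tr}F_A^2\longrightarrow *\operatorname{tr}F_{A_{\rm sp}}^2=\tfrac12\sum k_j^2 ,$$
where $*$ is the Hodge star of $g_K$.

Suppose that all $k_j$ vanish. Then $V|_D$ is trivial with a constant flag. Since $H^1(V|_D)=0$, there is an adapted holomorphic frame $(e_j)$ on a neighbourhood of all of $D$. Use this frame to construct $h_0$.

On the universal cover of the end, $(w^{-\alpha_j}e_j)$ is a holomorphic $h_0$-orthonormal frame. The matrix $H$ of $h$ in this frame solves $\Lambda\bar\partial(H^{-1}\partial H)=0$. By Proposition 6.1, $H^{\pm1}$ are bounded and $dH\to0$.

Let $\xi_1,\xi_2,\xi_3$ be the rotation fields of $S^2$, and put $J=(H^{-1}\xi_\mu H)_{\mu=1}^3$. This descends to a triple of endomorphisms of $V$ on the end. The equation for $H$ is rotation invariant, so differentiating it gives $\Lambda\bar\partial\partial_AJ=0$. Since $\Lambda F_A=0$, this says $\nabla_A^*\nabla_AJ=0$.

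Let $y(z)$ and $\epsilon(z)$ be the $L^2$ and supremum norms of $J$ on $\{z\}\times S^2$. Both tend to zero. On this sphere, $H$ is within $O(\epsilon)$ of a constant matrix and the connection form is $O(\epsilon)$. As $\xi_\mu H$ has mean zero, the mean of $J$ is $O(\epsilon y)$. The first non-zero eigenvalue of $S^2$ is 2, so
$$\int_{S^2}|\nabla_A^{S^2}J|^2\ge(2-C\epsilon)y^2 .$$
Integrate $\frac12\Delta|J|^2=|\nabla_AJ|^2$ over the sphere and use Kato's inequality in the $\Sigma$ directions. This gives
$$\Delta y\ge(2-C\epsilon)y\quad\text{where }y>0 .$$

By (2.1), $\Delta r^{-1/2}\le\frac34r^{-1/2}$. The maximum principle gives $y=O(r^{-1/2})$, and interior estimates on the cover give $\epsilon=O(r^{-1/2})$. Next, $\phi=r^{-1}-r^{-5/4}$ satisfies
$$\Delta\phi-(2-Cr^{-1/2})\phi=-\tfrac{13}{16}r^{-5/4}+O(r^{-3/2})<0$$
for large $r$. So $y=O(1/r)$, and then $|J|+|\nabla_AJ|=O(1/r)$.

In a coordinate patch of $S^2$, the matrix $H^{-1}\partial_\zeta H$ is a combination of the $J_\mu$ with coefficients that are smooth functions of $\zeta$. Hence
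$$F_A(\partial_\zeta,\cdot)=-\bar\partial(H^{-1}\partial_\zeta H)=O(1/r).$$
Taking adjoints gives the same bound for $F_A(\partial_{\bar\zeta},\cdot)$. An ASD form satisfies $|F|^2=2|F(e,\cdot)|^2$ for any unit vector $e$. So $|F_A|_g=r^{-2}|F_A|=O(r^{-3})$. ∎

## 7. Proof of Theorem B

### 7.1. The algebraic moduli space

Stable parabolic bundles of a fixed type have a quasi-projective moduli space $M$ [MY]. Real weights cause no difficulty here. Stability depends only on the integer parts of the sums $\sum_{j\in I}\alpha_j$, so it agrees with stability for suitable rational weights.

Near $V_*$, the space $M$ is the base of the Kuranishi family. Its tangent space is $H^1(\mathcal P)$ and the obstructions lie in $H^2(\mathcal P)$, where $\mathcal P\subset\mathcal End\,V$ is the sheaf of endomorphisms preserving the flag. Stability gives $H^0(\mathcal P)=\mathbb C$.

The quotient $\mathcal P/\mathcal End\,V(-D)$ is supported on $D$. So $H^2(\mathcal P)$ is a quotient of
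$$H^2(\mathcal End\,V(-D))=\operatorname{Hom}(V,V(-1,-2))^*.$$
A non-zero element of this Hom space, multiplied by a non-zero section of $\mathcal O(0,2)$, would give a non-zero parabolic endomorphism vanishing on $D$. This is impossible, so $M$ is smooth of dimension $1-\chi(\mathcal P)$.

Riemann–Roch gives $\chi(\mathcal End\,V)=n^2-2nc_2+(n-1)c_1^2$. The sheaf $\mathcal End\,V/\mathcal P$ has a filtration with quotients $\mathcal O_D(k_j-k_i)$ for $\alpha_i>\alpha_j$. The dimension formula follows.

### 7.2. Limits

We compare the topologies by taking limits of holomorphic sections, as in the compact case [DK]. The following estimate controls the end.

**Lemma 7.1.** *Let $\sigma$ be a holomorphic section of a Hermitian bundle on $X$ with $|\Lambda F|\le B$. If $\log|\sigma|\le o(r)$, then $|\sigma|\le C(B)\,r^B\|\sigma\|_{L^2(r\le4)}$.*

*Proof.* On $\{r\le3\}$ use $\Delta|\sigma|^2\ge-2B|\sigma|^2$ and the mean value inequality. Then apply Lemma 2.1(a) to $\log|\sigma|^2$. ∎

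Let $\Gamma(A;\lambda,b)$ be the space of sections of $V(0,b)|_X$ of order at least $\lambda$, with the inner product of $L^2(r\le4)$.

**Lemma 7.2.** *If $A_i\to A$ in $C^\infty_{\rm loc}$, then orthonormal $p$-tuples in $\Gamma(A_i;\lambda,b)$ subconverge in $C^\infty_{\rm loc}$ to an orthonormal $p$-tuple in $\Gamma(A;\lambda,b)$. In particular, $\dim\Gamma(A;\lambda,b)$ is upper semicontinuous in $A$.*

*Proof.* Apply Lemma 7.1 with the metric $e^{\lambda r}h_{FS}^b$ on $\mathcal O(0,b)$. This gives a uniform bound $|\sigma_i|^2\le Cr^Ce^{-\lambda r}$. Conclude by interior estimates and (4.1). ∎

**Lemma 7.3.** *Let $V_{i*}$, for $i\in\mathbb N\cup\{\infty\}$, be stable of parabolic degree zero, with instantons $A_i$. Suppose that on one smooth bundle over $X$ their holomorphic structures $\bar\partial_i$ and some adapted metrics $h_i'$ satisfy*
$$(\bar\partial_i,h'_i)\to(\bar\partial_\infty,h'_\infty)\text{ in }C^\infty_{\rm loc},\qquad|\Lambda F_{h'_i}|\le B,\qquad\mathcal E(A_i)\to\mathcal E(A_\infty).$$
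*Then $[A_i]\to[A_\infty]$.*

*Proof.* By Uhlenbeck's theorems, every subsequence has a further subsequence that converges, up to gauge and away from finitely many bubble points, to an instanton $A'$ on a bundle $E'\to X$. If there is a bubble point, then $\mathcal E(A')<\mathcal E(A_\infty)$.

Let $h_i$ be the metric of $A_i$. Let $\iota_i:(V_i,h_i')\to(V_i,h_i)$ be the positive multiple of the identity with $\|\iota_i\|_{L^2(r\le4)}=1$. Lemma 7.1 gives $|\iota_i|\le Cr^C$ uniformly.

A subsequence therefore converges, away from the bubble points, to a holomorphic map $\iota:V_\infty\to E'$ of polynomial growth. It is non-zero by dominated convergence, and it extends over the bubble points by Hartogs' theorem.

By Lemma 2.2, $\iota$ is parallel for $A_\infty$ and $A'$. Since $A_\infty$ is irreducible and the ranks agree, $\iota$ is invertible. So $[A']=[A_\infty]$, and there are no bubble points. ∎

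### 7.3. The homeomorphism

**From bundles to instantons.** Suppose $V_{i*}\to V_*$ in $M$. Trivialise the Kuranishi family smoothly, preserving the flags, so that $\bar\partial_i\to\bar\partial_V$ smoothly on $Z$.

Use the splitting of Lemma 4.1 for $V$, and take a fixed metric $h'$ equal to $\bigoplus|w|^{2\alpha_j}h_{FS}^{k_j}$ near $D$. It is adapted for every $V_{i*}$.

For each $\bar\partial_i$, the entries of $\beta''$ that lower the weight vanish on $D$. The estimates in Lemma 4.1 show that the entries of $\beta$ between different weights decay exponentially, uniformly in $i$. The entries between equal weights are uniformly bounded with their first derivatives. So $h'$ has uniformly bounded curvature, and Lemma 7.3 gives $[A_i]\to[A]$.

**From instantons to bundles.** Suppose $A_i\to A$, all irreducible and of the same type. Put $V^\nu=\ker(V\to V|_D/G_\nu)$, and define $V_i^\nu$ likewise.

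For each $\nu$, these bundles have fixed Chern classes, and all their subsheaves have degree at most zero. They therefore form a bounded family [HL, Theorem 3.3.7]. Fix $m$ such that all $V^\nu_i(m,m)$ and $V^\nu(m,m)$ are globally generated and have no higher cohomology. The nested spaces
$$H^0(V_i^\nu(m,m))=\Gamma(A_i;\gamma_\nu-m,m)$$
then have the same dimensions as those for $A$.

Choose orthonormal bases of $H^0(V_i(m,m))$ compatible with these subspaces. By Lemma 7.2 they subconverge to such a basis for $V$. The bases define quotients $\mathcal O(-m,-m)^{P}\to V_i$ and $\mathcal O(-m,-m)^{P}\to V$ in one Quot scheme.

For large $m'$, this Quot scheme embeds in a Grassmannian [HL, §2.2]. The embedding sends a quotient to its space of relations in $\mathbb C^P\otimes H^0(\mathcal O(m',m'))$. A limit of relations for $V_i$ is a relation for $V$ over $X$, hence over $Z$. The spaces of relations have equal dimensions, so the quotients converge.

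Each step of the flag is spanned on $D$ by a fixed subset of the basis. Consider the locally closed subset of the Quot scheme where the quotient is locally free and these spans have the prescribed constant ranks. It parametrises a family of parabolic bundles containing all $V_{i*}$ and $V_*$. Thus $V_{i*}\to V_*$ in $M$ along the subsequence. This applies to every subsequence, so the whole sequence converges. ∎

## 8. SU(2) instantons

In this section, stability of an ordinary bundle means slope stability for $\deg$. A *fibre* is a curve $\ell=\{z_0\}\times\mathbb P^1$ with $z_0\in\mathbb P^1$.

We use Serre's construction [HL, Theorem 5.1.1]: if $T$ is a finite set and $L,L'$ are line bundles with $H^2(L\otimes L'^{-1})=0$, there is a locally free extension of $L'\otimes I_T$ by $L$.

### 8.1. The algebraic data

By Theorem A, an SU(2) instanton falls into one of two cases.

* The weights are $(0,0)$ and $c_1(V)=0$. Parabolic stability is ordinary stability.
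* The weights are $(\alpha,1-\alpha)$ with $0<\alpha\le\frac12$, and $c_1(V)=(-1,0)$. A saturated line subsheaf $L$ has negative parabolic degree exactly when $\deg L\le-1$. So parabolic stability is again ordinary stability of $V$.

A parabolic line bundle of degree zero has weight zero, so reducible instantons occur only in the first case.

Thus $\mathcal M_0(c)$ and $\mathcal M_{1/2}(c)$ are the moduli spaces of stable bundles with $c_2=c$ and $c_1=0$ or $(-1,0)$ respectively. For $0<\alpha<\frac12$, the space $\mathcal M_\alpha(c,k)$ consists of pairs $(V,N)$. Here $V\in\mathcal M_{1/2}(c)$, and $N\subset V|_D$ is a line subbundle of degree $k$ and weight $1-\alpha$. The energies and dimensions in Theorem C now follow from Theorems A and B.

Given $(V,N)$, let $W$ be the sheaf of sections of order at least $-\alpha$. Equivalently, $W(-D)=\ker(V\to V|_D/N)$. Then
$$0\to V\to W\to\mathcal O_D(k)\to0,\qquad c_1(W)=0,\quad c_2(W)=c-k.\tag{8.1}$$
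Conversely, the surjection $W\to\mathcal O_D(k)$ determines $V$ and $N=\ker(V|_D\to W|_D)$. Since $W(-D)\subset V$, the bundle $W$ is semistable.

**Lemma 8.1.** *Let $W$ be a semistable rank two bundle with $c_1=0$. Then $c_2(W)\ge0$. If $c_2(W)=0$, then $W\cong\mathcal O^2$. If $c_2(W)>0$, then $h^0(W)\le1$. If $W$ is stable, then $c_2(W)\ge2$.*

*Proof.* We have $\chi(W)=2-c_2(W)$, and $H^2(W)=0$ by Serre duality. So $W$ has a non-zero section if $c_2(W)\le1$.

By semistability, a non-zero section has a finite zero scheme $T$. It gives an exact sequence $0\to\mathcal O\to W\to I_T\to0$, and $c_2(W)$ is the length of $T$. All claims follow, using $H^1(\mathcal O)=0$. ∎

### 8.2. Proof of Theorem C

**The ranges are necessary.** Lemma 8.1 gives $c\ge2$ for $\alpha=0$. Together with (8.1), it gives $k\le c$. For a stable $V$ with $c_1=(-1,0)$ we have $1\ge\chi(\mathcal End\,V)=4-4c$, so $c\ge1$.

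**Existence for $\alpha=0$.** Let $T$ consist of $c\ge2$ points that do not all lie on one line of either ruling. Take a locally free extension
$$0\to\mathcal O(0,-1)\to V\to I_T(0,1)\to0.$$
A line subsheaf of degree at least zero would map non-trivially to $I_T(0,1)$. That would put $T$ on a curve of degree at most one. So $V$ is stable, with $c_2(V)=c$.

**Existence for $\alpha>0$.** Choose a fibre $\ell$, a finite (possibly empty) set $T$ disjoint from $\ell$, and a locally free extension $0\to\mathcal O\to W\to I_T\to0$. Then $W|_\ell$ is trivial. For $d\ge1$, choose a surjection $W\to\mathcal O_\ell(d)$ and let $V$ be its kernel. This is a bundle with $c_1=(-1,0)$ and $c_2=|T|+d$.

A non-zero map $\mathcal O(a,b)\to W$ forces $a,b\le0$. So $V$ is stable provided $H^0(V)=0$. This holds because both maps
$$H^0(W)\to H^0(W|_\ell)\to H^0(\mathcal O_\ell(d))$$
are injective. The first is injective because $H^0(W(-1,0))=0$. The second is injective because one section cannot generate $\mathcal O_\ell(d)$.

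Taking $\ell=D$, $d=k$ and $|T|=c-k$ covers the cases $1\le k\le c$. Taking $\ell\ne D$, $d=c$ and $T=\emptyset$ gives a bundle $V$ that is trivial on $D$. Its restriction has subbundles of every degree $k\le0$. This also shows that $\mathcal M_{1/2}(c)$ is non-empty.

**Connectedness.** Walter [W, Proposition 2] proved the following. The stack of torsion-free sheaves $\mathcal F$ on $Z$ with given rank $\ge2$ and Chern classes, and with $\operatorname{Ext}^2(\mathcal F,\mathcal F(-D))=0$, is smooth and irreducible.

Semistable bundles satisfy this vanishing by Serre duality. Stable and semistable bundles form open substacks. Hence $\mathcal M_0(c)$ and $\mathcal M_{1/2}(c)$ are irreducible.

Now let $0<\alpha<\frac12$ and $k\le0$. The pairs $(V,N)$ with $V|_D$ trivial form a fibre bundle over an open substack of Walter's stack. The fibre is the irreducible space of rational maps of degree $|k|$. It remains to show that these pairs are dense.

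Since $H^2(\mathcal End\,V(-D))=0$, the restriction $H^1(\mathcal End\,V)\to H^1(\mathcal End\,V|_D)$ is onto. Deformations of $V$ are unobstructed, so every small deformation of $V|_D$ is induced by one of $V$. The pair $(V|_D,N)$ is an extension of $\mathcal O(|k|)$ by $\mathcal O(-|k|)$, and the general such extension has trivial middle term. Deforming the extension class proves density.

For $k>0$, apply the same argument to the semistable bundle $W$ and the quotient $W|_D\to\mathcal O_D(k)$ in (8.1). Stability of the kernel $V$ is an open condition. ∎

### 8.3. Proof of Theorem D

**The spaces $\mathcal R_k$.** If $c=k$, then $W=\mathcal O^2$ by Lemma 8.1. By §8.2, every surjection $\mathcal O^2\to\mathcal O_D(k)$ has stable kernel. So $\mathcal M_\alpha(k,k)$ is the space of these surjections modulo $\mathrm{GL}_2(\mathbb C)$. This is the open set of base-point-free pencils in $\operatorname{Gr}(2,H^0(\mathcal O_D(k)))$, which is $\mathcal R_k$. Its energy is $2\alpha k$. Taking $\alpha=\mathcal E/2k$ proves part 1.

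**The list for $0<\mathcal E\le1$.** The reducible instantons are $\mathcal O(-k,k)\oplus\mathcal O(k,-k)$, of energy $2k^2$. They do not occur in this range, and neither does $\mathcal M_0(c)$. For $0<\alpha<\frac12$,
$$\mathcal E=(1-2\alpha)(c-k)+2\alpha c$$
is a strict convex combination of the integers $c-k\ge0$ and $c\ge1$. So either $c=k$, or $(c,k)=(1,0)$ and $\mathcal E=1$. Together with $\mathcal M_{1/2}(1)$, this gives the sets listed in parts 2 and 3.

**The spaces with $c=1$.** For a fibre $\ell$ put
$$V_\ell=\ker\big(H^0(\mathcal O_{S^2}(1))\otimes\mathcal O_Z\to\mathcal O_\ell(1)\big).$$
This bundle restricts to $\mathcal O(1)\oplus\mathcal O(-1)$ on $\ell$ and is trivial on the other fibres. So $\ell\mapsto V_\ell$ is an injective morphism from $\mathbb P^1$ to the smooth connected curve $\mathcal M_{1/2}(1)$. It is therefore an isomorphism.

The bundle $\mathcal O(1)\oplus\mathcal O(-1)$ has no line subbundle of degree zero. A point of $\mathcal M_\alpha(1,0)$ thus consists of a fibre $\ell\ne D$ and a line in $H^0(\mathcal O_{S^2}(1))$. Hence $\mathcal M_\alpha(1,0)\cong\mathbb C\times\mathbb P^1$.

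The rotation group fixes each $V_\ell$ and the point $\mathcal R_1$. It has no fixed point on $\mathcal M_\alpha(1,0)$, or on $\mathcal R_k$ for $k\ge2$, because the spaces $H^0(\mathcal O_{S^2}(k))$ are irreducible representations of SU(2). This identifies the instantons of [NO].

**The components.** Fix $\mathcal E\in(0,1]$. We show that $c=c_2(V)$ is locally constant on the space of all instantons of energy $\mathcal E$.

Let $A_i\to A$, and choose $m\geq0$ such that $V(m,m)$ has no higher cohomology. Stability gives $H^2(V_i(m,m))=0$. By Lemma 7.2, for large $i$,
$$\chi(V_i(m,m))\le h^0(V_i(m,m))\le h^0(V(m,m))=\chi(V(m,m)).$$
So $c_2(V_i)\ge c_2(V)$, and each set $\{c\le p\}$ is closed.

For $p\ge2$, the space $\Gamma(A;-\mathcal E/2p,0)$ equals $H^0(W)$ if $\alpha\le\mathcal E/2p$, and equals $H^0(V)=0$ otherwise. By Lemma 8.1, it has dimension at least two exactly on $\bigcup_{k\ge p}\mathcal R_k=\{c\ge p\}$. By Lemma 7.2 this set is also closed. So $c$ is locally constant.

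The level sets of $c$ are the connected spaces $\mathcal R_k$, except for the level set $\{c=1\}$ when $\mathcal E=1$. That level set is the union in part 3, and each member of the union is connected.

To join these members, fix $\ell\ne D$ and a constant line $N\subset V_\ell|_D$. Let $\alpha$ vary in $(0,\frac12]$, forgetting $N$ at $\alpha=\frac12$. Near $D$ we have $V_\ell=\mathcal O^2$. In a constant frame whose second vector spans $N$, the metrics $\operatorname{diag}(|w|^{2\alpha},|w|^{2-2\alpha})$ are adapted and flat. Extend them over $X$, smoothly in $\alpha$.

By Lemma 7.3, the corresponding unit-energy instantons form a continuous path. This path meets $\mathcal M_{1/2}(1)$ and every $\mathcal M_\alpha(1,0)$. Hence the union is connected. ∎
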